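\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cN}{\mathcal N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for the generalized Zakharov-Kuznetsov equation]{A note on the supercritical Zakharov-Kuznetsov equation: A sharp criterion for blow-up in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the equation $u_t+\p_x\Delta u+\p_x(|u|^ku)=0$ in $\R^d$, for solutions that are radial in the $d-1$ transverse variables. Let $s_k=d/2-2/k$ be the scaling index. For $d\geq4$ and $1/2<s_k\leq1$ we prove that every $H^1$ solution with mass-energy below that of the ground state, and with larger gradient, blows up in finite time. This covers all symmetric data of negative energy, with no condition on size or decay. It includes the energy-critical modified Zakharov-Kuznetsov equation in $\R^4$, and it also holds for the quadratic equation in $\R^6$. In $\R^3$ we obtain the same conclusion for $1/2<s_k\leq7/12$, under a finite variance condition.
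\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

The subject of this note is the formation of singularities in the initial-value problem (IVP) for the generalized Zakharov-Kuznetsov (gZK) equation in dimension $d=n+1$:
\begin{equation}\label{gzk}
\begin{cases}
u_t+\p_x\Delta u+\p_x f(u)=0, \qquad (x,y)\in\R\times\R^n,\quad t>0,\\
u(x,y,0)=u_0(x,y).
\end{cases}
\end{equation}
Here $u$ is real, $\Delta=\p_x^2+\Delta_y$, and $f(u)=|u|^ku$ with $k>0$. When $k=1$ we also allow $f(u)=u^2$. The quadratic equation was derived in \cite{ZK} for ion-acoustic waves in a plasma with a magnetic field along the $x$-axis. For $n=0$ one recovers the generalized Korteweg-de Vries (gKdV) equation. Smooth solutions conserve the mass and the energy,
$$
M(u)=\int u^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac{\cN(u)}{k+2},\qquad\text{where}\quad \cN(u)=\int uf(u).
$$

The equation is invariant under $u\mapsto\lambda^{2/k}u(\lambda x,\lambda y,\lambda^3t)$. This map preserves the norm of $\dot H^{s_k}(\R^d)$, where
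$$
s_k=\frac d2-\frac2k.
$$
We work in the $L^2$-supercritical range $0<s_k\leq1$. If $s_k<1$, let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^{k+1}=0$. If $s_k=1$, let $Q$ be a positive radial $\dot H^1$ solution of $\Delta Q+Q^{k+1}=0$; in that case all factors with exponent $1-s_k$ or $(1-s_k)/s_k$ are omitted below. Our starting point is the following result of Farah, Linares, and Pastor.

\begin{theorem}[\cite{FLP}]\label{known}
Let $d=2$ and $f(u)=u^{k+1}$, with $k\geq3$ an integer. Suppose $u_0\in H^1(\R^2)$ has nonnegative energy and satisfies
\begin{gather}
E(u_0)M(u_0)^{(1-s_k)/s_k}<E(Q)M(Q)^{(1-s_k)/s_k},\label{ME}\\
\|\nabla u_0\|_{L^2}^{s_k}\|u_0\|_{L^2}^{1-s_k}<\|\nabla Q\|_{L^2}^{s_k}\|Q\|_{L^2}^{1-s_k}.\label{below}
\end{gather}
Then the solution is global, and \eqref{below} persists for all times.
\end{theorem}

The proof uses the sharp Gagliardo-Nirenberg inequality to trap the solution, as Kenig and Merle \cite{KM} and Holmer and Roudenko \cite{HR} had done for the nonlinear Schr\"odinger (NLS) equation. We are interested in the opposite case, which is not treated in \cite{FLP}: condition \eqref{ME} holds and
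\begin{equation}\label{above}
\|\nabla u_0\|_{L^2}^{s_k}\|u_0\|_{L^2}^{1-s_k}>\|\nabla Q\|_{L^2}^{s_k}\|Q\|_{L^2}^{1-s_k}.
\end{equation}
Every nonzero $u_0$ with $E(u_0)\leq0$ is of this type.

For NLS, such data blow up in finite time under various side conditions, by the virial argument of Glassey \cite{Gl}; see \cite{OT}, \cite{Ma}, \cite{KM}, \cite{HR} and the recent work \cite{LY}. The gKdV and gZK equations have no exact variance identity, and the blow-up results in the literature rely on an analysis near the solitary wave. For gKdV they concern the $L^2$-critical power (Martel and Merle \cite{MM}) and slightly larger powers (Koch \cite{Ko}, Lan \cite{La}). For the $L^2$-critical gZK equation in $\R^2$, Farah, Holmer, Roudenko, and Yang \cite{FHRY} showed that solutions with negative energy and mass close to $M(Q)$ blow up in finite or infinite time. Finite time blow-up near $Q$ for the same equation is studied in \cite{CLY} and \cite{BGMY}. In the supercritical case the solitary waves are unstable (see de Bouard \cite{dB}), and blow-up in finite time was conjectured by Klein, Roudenko, and Stoilov \cite{KRS} on the basis of two-dimensional simulations. In high dimensions, small data at the scaling regularity were treated by Herr and Kinoshita \cite{HK} and by Kinoshita \cite{Ki}.

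We prove here a criterion of Glassey type for \eqref{gzk}. A function is called \emph{cylindrical} if it depends only on $x$ and $|y|$, and $H^1_c$ denotes the cylindrical functions in $H^1(\R^d)$. By a \emph{solution on $[0,T)$} we mean a distributional solution
$$
u\in L^\infty_{\rm loc}([0,T);H^1_c)\cap C([0,T);L^2\cap L^{k+2})
$$
of \eqref{gzk} such that $M(u(t))=M(u_0)$ and $E(u(t))\leq E(u_0)$ for all $t$. Uniqueness in this class is not needed, because our theorems apply to all of its members. Standard arguments give the following.

\begin{proposition}\label{local}
Let $d\geq3$, $0<s_k<1$, and $u_0\in H^1_c$. Then \eqref{gzk} has a local solution. Every solution extends to an interval $[0,T)$ such that either $T=\infty$ or $\limsup_{t\uparrow T}\|\nabla u(t)\|_{L^2}=\infty$. If \eqref{ME} and \eqref{below} hold, then $T=\infty$.
\end{proposition}

Our main result shows that condition \eqref{below} is sharp.

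\begin{theorem}\label{main}
Let $d\geq4$ and $1/2<s_k\leq1$, that is, $\frac4{d-1}<k\leq\frac4{d-2}$. Suppose $u_0\in H^1_c$ satisfies \eqref{ME} and \eqref{above}. Then there is $T_*=T_*(u_0)<\infty$ such that \eqref{gzk} has no solution on $[0,T)$ with $T>T_*$.
\end{theorem}

In three dimensions we need some decay in $y$, and the range of powers is smaller.

\begin{theorem}\label{main3}
Let $d=3$ and $1/2<s_k\leq7/12$, that is, $2<k\leq24/11$. Suppose $u_0\in H^1_c$ satisfies \eqref{ME} and \eqref{above}, and $u_0=\p_xv_0$ with $(1+|y|)v_0\in L^2(\R^3)$. Then the conclusion of Theorem \ref{main} holds.
\end{theorem}

\begin{corollary}\label{cor}
Let $d$, $k$, and $u_0$ be as in Theorem \ref{main} or Theorem \ref{main3}.
\begin{itemize}
\item[(i)] If $s_k<1$, every maximal solution has a finite lifespan $T$ and satisfies $\limsup_{t\uparrow T}\|\nabla u(t)\|_{L^2}=\infty$. There are such data $u_0$ in every $H^1$-neighborhood of $Q$.
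\item[(ii)] Let $d=4$ and $f(u)=u^3$, or $d=6$ and $f(u)=u^2$. If in addition $u_0\in H^m(\R^d)$ with $m>d/2+1$, then the $H^m$-norm of the unique $H^m$ solution tends to infinity in finite time.
\end{itemize}
\end{corollary}

Let us describe the method. Put $v=\p_x^{-1}u$ and $V=\int v\,y\cdot\nabla_yu$. Formally,
\begin{equation}\label{formal}
\frac12\frac d{dt}\int|y|^2v^2=2V-\int|y|^2vf(u),\qquad \frac{dV}{dt}=2K(u),
\end{equation}
where
$$
K(u)=\|\nabla_yu\|_{L^2}^2-\frac{nk}{2(k+2)}\,\cN(u).
$$
We combine \eqref{formal} with two ideas. The first is the trapping argument used in \cite{FLP}, which we apply after rescaling $x$ and $y$ separately. It shows that $-V$ grows at least like a quantity $G(t)$ that dominates $\int_0^t\|\nabla u\|_{L^2}^2$. The second is to control the nonlinearity by the decay and Strichartz estimates of the linear group, together with the conserved quantities. On cylindrical functions this group behaves like the two-dimensional one. We use this to bound the time integral of the term $\int|y|^2vf(u)$, which has no sign, by $(1+t)G^{1-\theta}$ with $\theta>0$. Since the variance is nonnegative, it follows that $\int_0^tG\lesssim(1+t)G^{1-\theta}$. This inequality cannot hold for all times.

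Several other ingredients are borrowed. Virial identities in the transverse variables alone go back to Turitsyn and Falkovich \cite{TF} and Saut \cite{Sa} for the Kadomtsev-Petviashvili equation, where no error term appears. The truncation of the weight is due to Ogawa and Tsutsumi \cite{OT}; for cylindrical symmetry see Martel \cite{Ma}. A nonlocal variance with a nonlinear error was used by Boulenger and Lenzmann \cite{BL} for the biharmonic NLS equation. The reduction of the linear flow to a Schr\"odinger flow in $y$ appears in \cite{HK}.

\begin{remark}
The symmetry $(x,t)\mapsto(-x,-t)$ gives the same results for negative times. Our results do not cover nonsymmetric data, dimension two, or the range $s_k\leq1/2$. In particular, the cubic equation in $\R^3$ is just outside their scope. For that equation $K(u)=2E(u)-\|u_x\|_{L^2}^2$, which does not control $\nabla_yu$.
\end{remark}

Section \ref{prelim} contains the notation and the linear estimates. In Section \ref{locsec} we prove the trapping lemma and Proposition \ref{local}. Section \ref{virsec} deals with the virial identity. Theorems \ref{main} and \ref{main3} are proved in Sections \ref{highsec} and \ref{threesec}, and Corollary \ref{cor} at the end of the latter.

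\section{Notation and Preliminaries}\label{prelim}

We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$. Integrals with no domain are over $\R^d$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing. The norm of $L^q([0,t];L^p(\R^d))$ is denoted by $\|\cdot\|_{L^q_tL^p}$. We set
$$
r=|y|,\qquad \omega=\min\{r,1\},\qquad \sigma=\frac{n-1}2.
$$
The Fourier variables dual to $(x,y)$ are $(\xi,\eta)$. The linear group $U(t)=e^{-t\p_x\Delta}$ has symbol $e^{it\xi(\xi^2+|\eta|^2)}$. For $N>0$, $P_N$ is the Fourier projection onto $\{|\xi|\leq N\}$, and $P_N^\perp=1-P_N$. Both commute with multiplication by functions of $y$. We fix an even function $\chi\in C_c^\infty(-2,2)$ that equals $1$ on $[-1,1]$ and is nonincreasing on $[0,\infty)$. Finally, $S_\varepsilon$ denotes convolution in $\R^d$ with a nonnegative radial $C_c^\infty$ mollifier at scale $\varepsilon$.

For $n\geq3$ we shall use Hardy's inequality $\|g/r\|_{L^2}\lesssim\|\nabla_yg\|_{L^2}$. The symmetry enters through the next lemma.

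\begin{lemma}\label{weighted}
Let $n\geq2$.
\begin{itemize}
\item[(i)] If $g\in H^1_c$, $q\geq2$, and $b\geq-2$, then
\begin{equation}\label{wgn}
\int r^{b+n-1}|g|^{q+2}\lesssim\|\nabla g\|_{L^2}^2\int r^b|g|^q.
\end{equation}
\item[(ii)] If $z\in L^2$ and $z_x\in H^1_c$, then
\begin{equation}\label{high}
\|r^\sigma P_N^\perp z\|_{L^\infty}\lesssim N^{-1/2}\|z_x\|_{L^2}^{1/2}\|\nabla_yz_x\|_{L^2}^{1/2}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $\Phi=|g|^{(q+2)/2}$ and $a=n-1+b/2\geq0$. For almost every $(x,r)$,
$$
r^a\Phi(x,r)\leq\int_0^\infty\rho^a|\p_r\Phi(x,\rho)|\,d\rho,\qquad r^a\Phi(x,r)\leq\int_\R r^a|\p_x\Phi(x',r)|\,dx'.
$$
Multiply these bounds and integrate with respect to $dx\,dr$. This shows that the left side of \eqref{wgn} is at most $C(\int r^{b/2}|g|^{q/2}|\nabla g|)^2$. Now apply the Cauchy-Schwarz inequality.

(ii) A radial function $h$ on $\R^n$ satisfies $r^{2\sigma}|h|^2\lesssim\|h\|_{L^2}\|\nabla h\|_{L^2}$ (Strauss \cite{St}). If $h_\xi$ is the Fourier transform of $z_x$ in $x$, the left side of \eqref{high} is therefore bounded by
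$$
C\int_{|\xi|>N}|\xi|^{-1}\|h_\xi\|_{L^2_y}^{1/2}\|\nabla_yh_\xi\|_{L^2_y}^{1/2}\,d\xi.
$$
H\"older's inequality and Plancherel's theorem give \eqref{high}.
\end{proof}

We next prove weighted versions of the two-dimensional decay and Strichartz estimates in \cite{LP} and \cite[Lemma 2.1 and Proposition 5.1]{FLP}. For $z_0\in L^2$ and $F_1,F_2\in L^1_{\rm loc}([0,T);L^2)$, let
\begin{equation}\label{duhamel}
z(t)=U(t)z_0+\int_0^tU(t-t')(F_1+F_2)(t')\,dt'.
\end{equation}

\begin{lemma}\label{strichartz}
If $z_0$, $F_1$, and $F_2$ are cylindrical, then for all $N>0$,
$$
\|r^\sigma P_Nz\|_{L^4_tL^\infty}\lesssim N^{1/4}\big(\|z_0\|_{L^2}+\|F_1\|_{L^1_tL^2}\big)+N^{1/2}\|r^{-\sigma}F_2\|_{L^{4/3}_tL^1}.
$$
\end{lemma}

\begin{proof}
The kernel of $e^{is\Delta_y}$ is $(4\pi is)^{-n/2}e^{i|y-y'|^2/4s}$. The average of $e^{-iy\cdot y'/2s}$ over the sphere $|y'|=r'$ is $O((rr'/|s|)^{-\sigma})$. Hence, for radial $h$,
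$$
\|r^\sigma e^{is\Delta_y}h\|_{L^\infty_y}\lesssim|s|^{-1/2}\|r^{-\sigma}h\|_{L^1_y}.
$$
At the frequency $\xi$, the group $U(t)$ acts as $e^{it\xi^3}e^{-it\xi\Delta_y}$. Integrating over $|\xi|\leq N$, we obtain for cylindrical $g$
\begin{equation}\label{decay}
\|r^\sigma U(t)P_Ng\|_{L^\infty}\lesssim N^{1/2}|t|^{-1/2}\|r^{-\sigma}g\|_{L^1}.
\end{equation}
The term with $F_2$ is estimated by \eqref{decay} and the Hardy-Littlewood-Sobolev inequality. Since $P_N^2=P_N$, the $TT^*$ argument gives the bound for $z_0$. The bound for $F_1$ then follows from Minkowski's inequality.
\end{proof}

In three dimensions we need a gain at high transverse frequencies. A \emph{radial field} is a vector field of the form $g_0(x,r)\,y/r$. For $L>0$, let $\Pi_L$ be the Fourier multiplier with symbol $1-\chi(|\eta|/L)$.

\begin{lemma}\label{strichartz3}
Let $n=2$. If $z_0$, $F_1$, and $F_2$ are radial fields, then for all $L>0$,
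\begin{align*}
\|z\|_{L^\infty_tL^2}&\lesssim\|z_0\|_{L^2}+\|F_1\|_{L^1_tL^2}+\|r^{-1/2}F_2\|_{L^{3/2}_tL^1},\\
\|r^{1/2}\Pi_Lz\|_{L^{12/5}_tL^\infty}&\lesssim L^{-1/4}\big(\|z_0\|_{L^2}+\|F_1\|_{L^1_tL^2}\big)+L^{-1/2}\|r^{-1/2}F_2\|_{L^{12/7}_tL^1}.
\end{align*}
\end{lemma}

\begin{proof}
As in the previous proof, it suffices to show that, for radial fields $g$ and $l=1,2$,
\begin{equation}\label{decay3}
\begin{split}
\|r^{1/2}U(t)g\|_{L^\infty}&\lesssim|t|^{-2/3}\|r^{-1/2}g\|_{L^1},\\
\|r^{1/2}U(t)\Pi_L^lg\|_{L^\infty}&\lesssim L^{-1/2}|t|^{-5/6}\|r^{-1/2}g\|_{L^1}.
\end{split}
\end{equation}
Let $\zeta\in C_c^\infty(1/2,2)$ generate a dyadic partition of unity on $(0,\infty)$. For dyadic $\lambda$, consider the two-dimensional kernel
$$
I_\lambda(x,s,t)=\int_{\R^2}e^{i(x\xi+s\rho+t\xi(\xi^2+\rho^2))}\zeta(\rho/\lambda)\,d\xi d\rho.
$$
We claim that
\begin{equation}\label{kernel}
|I_\lambda(x,s,t)|\lesssim\min\{\lambda|t|^{-1/3},\ \lambda^{-1/2}|t|^{-5/6}\}.
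\end{equation}
The first bound holds because the integral in $\xi$ is an Airy integral of size $O(|t|^{-1/3})$. For the second, set $\xi=a+b$ and $\rho=\sqrt3(a-b)$ as in \cite{GH}, so that $\xi(\xi^2+\rho^2)=4(a^3+b^3)$. On the support of $\zeta(\rho/\lambda)$,
$$
1=\big(1-\chi(16a/\lambda)\big)+\chi(16a/\lambda)\big(1-\chi(16b/\lambda)\big).
$$
The factors $\zeta(\rho/\lambda)$ and $\chi(16a/\lambda)$ are Fourier transforms of measures of mass $O(1)$, so they may be dropped from an $L^\infty$ estimate. Each of the two terms is then a product of two one-dimensional integrals. One is an Airy integral. The other is restricted to frequencies of size at least $\lambda/16$, and is $O((\lambda|t|)^{-1/2})$ by van der Corput's lemma. This proves \eqref{kernel}.

On radial fields the Fourier transform in $y$ is the Hankel transform of order one. Put $j(s)=s^{1/2}J_1(s)$. For $l=0,1,2$, the norm of $r^{1/2}U(t)\Pi_L^l\zeta(|\nabla_y|/\lambda)r^{1/2}$ from $L^1$ to $L^\infty$, on radial fields, is thus bounded by a constant times
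$$
\sup_{x,r,r'}\Big|\int_{\R^2}e^{i(x\xi+t\xi(\xi^2+\rho^2))}\zeta(\rho/\lambda)\,\big(1-\chi(\rho/L)\big)^l\,j(r\rho)\,j(r'\rho)\,d\xi d\rho\Big|.
$$
By the asymptotics of $J_1$, we have $j(s)=\operatorname{Re}(e^{is}a_0(s))$ with $|a_0(s)|+s|a_0'(s)|\lesssim1$ for $s>0$. Localize the product of the last three factors smoothly to $\rho\sim\lambda$ and rescale by $\lambda$. The result is a sum of four modulations of functions bounded in $H^1(\R)$. It is therefore the Fourier transform of a measure of mass $O(1)$, and the supremum obeys the bound \eqref{kernel}. Summing over all $\lambda$ if $l=0$, and over $\lambda\geq L/2$ if $l=1,2$, we get \eqref{decay3}.
\end{proof}

Both blow-up proofs end with the following elementary fact.

\begin{lemma}\label{ode}
Let $0<\theta<1$ and $C_1>0$. Suppose $G$ is continuous on $[0,T']$, $G(t)\geq1+t$, and
$$
\int_0^tG(t')\,dt'\leq C_1(1+t)G(t)^{1-\theta},\qquad 0\leq t\leq T'.
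$$
Then $T'$ is bounded by a constant depending only on $C_1$ and $\theta$.
\end{lemma}

\begin{proof}
Let $Z(t)=(1+t)^{-1}\int_0^tG$ and $p=1/(1-\theta)>1$. Since $Z(t)\geq t/2$, there is $t_0=t_0(C_1,\theta)>0$ such that
$$
(1+t)Z'=G-Z\geq(Z/C_1)^p-Z\geq\tfrac12(Z/C_1)^p,\qquad t\geq t_0.
$$
If $T'>t_0$, this gives $\log\frac{1+T'}{1+t_0}\leq2C_1^p\int_{t_0/2}^\infty Z^{-p}\,dZ$.
\end{proof}

\section{Local and global solutions: Proof of Proposition \ref{local}}\label{locsec}

We recall the sharp inequality of Weinstein \cite{We} for $s_k<1$, and of Aubin and Talenti \cite{Ta} for $s_k=1$.

\begin{theorem}\label{best}
Let $0<s_k\leq1$. The best constant in
$$
\|g\|_{L^{k+2}}^{k+2}\leq C\|\nabla g\|_{L^2}^{dk/2}\|g\|_{L^2}^{k(1-s_k)},\qquad g\in H^1(\R^d),
$$
is attained at $Q$. Moreover, $\|\nabla Q\|_{L^2}^2=\frac{dk}{2(k+2)}\int Q^{k+2}$.
\end{theorem}

Given $u_0\neq0$, put
$$
\kappa=\frac1d\|\nabla Q\|_{L^2}^2\left(\frac{M(Q)}{M(u_0)}\right)^{(1-s_k)/s_k}.
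$$
Since $E(Q)=\frac{s_k}d\|\nabla Q\|_{L^2}^2$, condition \eqref{ME} reads $E(u_0)<s_k\kappa$. For $g\in H^1$ with $M(g)=M(u_0)$, define
$$
X(g)=\frac{\|\nabla g\|_{L^2}^2}{d\kappa},\qquad Y(g)=\frac{k\,\cN(g)}{2(k+2)\kappa}.
$$
Conditions \eqref{below} and \eqref{above} become $X(u_0)<1$ and $X(u_0)>1$. By Theorem \ref{best} and the definition of the energy,
\begin{equation}\label{XY}
Y\leq X^{dk/4},\qquad \frac{2E}\kappa=dX-\frac4kY.
\end{equation}
As $dk/4>1$, we see in particular that $E(u_0)\leq0$ forces $X(u_0)>1$.

\begin{lemma}\label{trap}
Let $u$ be a solution with $u_0\neq0$ satisfying \eqref{ME}. Then either $X(u(t))<1$ and $Y(u(t))<1$ for all $t$, or $X(u(t))>1$ and $Y(u(t))>1$ for all $t$.
\end{lemma}

\begin{proof}
The bound $E(u(t))<s_k\kappa$ means that $d(X-1)<\frac4k(Y-1)$. Together with $Y\leq X^{dk/4}$, it shows that at each time $X$ and $Y$ are both smaller than $1$ or both larger than $1$. It remains to note that $Y(u(t))$ is continuous in $t$.
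\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
We follow the compactness method of \cite[Section 3.3]{Ca}. Consider the problem
$$
\p_tu_\varepsilon+\p_x\big(\Delta u_\varepsilon+S_\varepsilon f(S_\varepsilon u_\varepsilon)\big)=0,\qquad u_\varepsilon(0)=S_\varepsilon u_0.
$$
Its nonlinearity is Lipschitz from bounded sets of $L^2$ into every $H^m$. It conserves the mass and the quantity $\frac12\|\nabla u_\varepsilon\|_{L^2}^2-\frac1{k+2}\cN(S_\varepsilon u_\varepsilon)$. So it has a unique global solution, which is cylindrical and belongs to every $H^m$.

Let $B=1+\|u_0\|_{H^1}$. As long as $\|u_\varepsilon\|_{H^1}\leq2B$, we have $\|\p_tu_\varepsilon\|_{H^{-2}}\leq C(B)$. Since $k+2<2d/(d-2)$, interpolation shows that $u_\varepsilon$ is H\"older continuous in time with values in $L^2\cap L^{k+2}$, uniformly in $\varepsilon$. The conservation laws then give $\|u_\varepsilon(t)\|_{H^1}^2\leq B^2+C(B)t^\nu$ for $t\leq 1$ and some $\nu>0$. Hence the bound $2B$ holds on an interval $[0,t_B]$ depending only on $B$.

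For $\rho\geq1$, let $\chi_\rho=1-\chi(|(x,y)|/\rho)$. Then
$$
\frac d{dt}\int\chi_\rho u_\varepsilon^2=2\int\p_x(\chi_\rho u_\varepsilon)\Delta u_\varepsilon+2\int f(S_\varepsilon u_\varepsilon)\,\p_x\big(\chi_\rho S_\varepsilon u_\varepsilon+[S_\varepsilon,\chi_\rho]u_\varepsilon\big).
$$
Integration by parts and the bound $\|\p_x[S_\varepsilon,\chi_\rho]g\|_{L^{k+2}}\lesssim\rho^{-1}\|g\|_{L^{k+2}}$ show that the right side is at most $C(B)/\rho$. By the theorems of Rellich and Arzel\`a-Ascoli, a subsequence of $u_\varepsilon$ converges in $C([0,t_B];L^2\cap L^{k+2})$ as $\varepsilon\to0$. The limit solves \eqref{gzk} and conserves the mass. The energy inequality follows from weak lower semicontinuity.

If a solution is bounded in $H^1$ on a finite interval $[0,T)$, the same H\"older estimate gives a limit $u(T)\in H^1_c$ with $M(u(T))=M(u_0)$ and $E(u(T))\leq E(u_0)$. We may restart from it, and iteration gives the stated alternative. The last assertion follows from Lemma \ref{trap}.
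\end{proof}

\section{The transverse virial identity}\label{virsec}

From now on $d\geq3$, $1/2<s_k\leq1$, and $u$ is a solution on $[0,T)$ whose datum satisfies \eqref{ME} and \eqref{above}. Constants may depend on $d$, $k$, and $u_0$, but not on $T$ or on the choice of solution. Lemma \ref{trap} gives $\cN(u(t))>0$. We define
$$
D(t)=1+\|\nabla u(t)\|_{L^2}^2+\cN(u(t)),\qquad G(t)=1+\int_0^tD(t')\,dt'.
$$

\begin{lemma}\label{coercive}
There is $c_0>0$ such that $K(u(t))\leq-c_0D(t)$ on $[0,T)$.
\end{lemma}

\begin{proof}
Fix $t$ and put
$$
\alpha=\frac{\|u_x\|_{L^2}^2}\kappa,\qquad\beta=\frac{\|\nabla_yu\|_{L^2}^2}{n\kappa},\qquad\gamma=n-\frac4k=2s_k-1\in(0,1].
$$
Eliminating $\cN(u)$ by means of the energy, we find
\begin{equation}\label{Kformula}
K(u)=\frac{nk\kappa}4\Big(\frac{2E(u)}\kappa-\alpha-\gamma\beta\Big).
\end{equation}
By \eqref{ME} there is $e\in[0,1)$, depending only on $u_0$, such that $2E(u)/\kappa\leq e(1+\gamma)$. We claim that
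\begin{equation}\label{claim}
\alpha+\gamma\beta>1+\gamma.
\end{equation}
Lemma \ref{trap} says that $\alpha+n\beta>1+n$. This implies \eqref{claim} if $\beta\leq1$.

Suppose $\beta>1$. The function $u(\lambda^nx,y/\lambda)$ has the same values of $M$ and $Y$ as $u$. For $\lambda^{2d}=\beta/\alpha$, its value of $X$ is $(\alpha\beta^n)^{1/d}$. So \eqref{XY} and the concavity of $s\mapsto s^{k/4}$ give
$$
\frac4kY(u)\leq\frac4k(\alpha\beta^n)^{k/4}=\frac4k\beta(\alpha\beta^\gamma)^{k/4}\leq\beta\Big(\frac4k-1+\alpha\beta^\gamma\Big).
$$
Consequently,
$$
1+\gamma>\frac{2E(u)}\kappa\geq\alpha+(1+\gamma)\beta-\alpha\beta^{1+\gamma}.
$$
Since $0<\beta^{1+\gamma}-1\leq(1+\gamma)\beta^\gamma(\beta-1)$, we deduce $\alpha>\beta^{-\gamma}\geq1-\gamma(\beta-1)$. This proves \eqref{claim}.

By \eqref{Kformula} and \eqref{claim},
$$
K(u)\leq-\frac{nk\kappa}4(1-e)(\alpha+\gamma\beta)\leq-c\big(1+\|\nabla u\|_{L^2}^2\big).
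$$
The definition of $K$ then yields $\cN(u)\lesssim\|\nabla u\|_{L^2}^2-K(u)\lesssim-K(u)$ as well.
\end{proof}

For $R\geq1$, define
$$
\varphi(y)=\int_0^{|y|}s\chi(s/R)\,ds,\qquad A=\nabla\varphi\cdot\nabla+\tfrac12\Delta\varphi.
$$
Then $\varphi=r^2/2$ for $r\leq R$, and $\varphi$ is constant for $r\geq2R$. The Hessian of $\varphi$ in $y$ satisfies $\nabla^2\varphi\leq I$. Moreover $|\nabla\varphi|\leq r$, $|\nabla^2\varphi|\lesssim1$, and $|\Delta^2\varphi|\lesssim R^{-2}$, uniformly in $R$.

In general $\p_x^{-1}u$ is not in $L^2$. We therefore subtract a free solution $h(t)=U(t)h_0$, with $h_0\in H^1_c$, and discard the frequencies $|\xi|\leq\delta$. For $\delta>0$, put
\begin{equation}\label{wv}
w=P_\delta^\perp(u-h),\qquad v=\p_x^{-1}w,\qquad V=\int v\,\nabla\varphi\cdot\nabla w.
\end{equation}
The functions $v$ and $w$ are locally bounded in $H^1_c$ and continuous in $L^2$. They satisfy
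\begin{equation}\label{veq}
v_t=-\Delta w-P_\delta^\perp f(u)\quad\text{in }L^\infty_{\rm loc}([0,T);H^{-1}).
\end{equation}

\begin{lemma}\label{virial}
Assume $\omega f(u)\in L^\infty_{\rm loc}([0,T);L^2)$. Then $V$ is locally Lipschitz on $[0,T)$ and
\begin{equation}\label{virid}
V'=2\int\nabla^2\varphi(\nabla_yw,\nabla_yw)-\frac12\int w^2\Delta^2\varphi-\frac k{k+2}\int uf(u)\Delta\varphi+2\int f(u)A(u-w).
\end{equation}
\end{lemma}

\begin{proof}
Since $\int vv_x\Delta\varphi=0$, we have $V=\langle v,Aw\rangle$. Let $V_\varepsilon=\langle S_\varepsilon v,AS_\varepsilon w\rangle$, which converges to $V$ at each time as $\varepsilon\to0$. The operator $A\p_x$ is symmetric, and $A$ commutes with $P_\delta^\perp$. Hence \eqref{veq} gives
$$
V_\varepsilon'=-2\langle\Delta S_\varepsilon w,AS_\varepsilon w\rangle-2\langle S_\varepsilon f(u),AS_\varepsilon w\rangle.
$$
After integration by parts, the first term equals the first two terms of \eqref{virid} with $S_\varepsilon w$ in place of $w$. These converge because $w\in H^1$.

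For the second term, let $q=(k+2)/(k+1)$, so that $d(1/q-1/2)\leq1$. Since $\nabla\varphi$ is Lipschitz, Young's inequality gives, for $\varepsilon\leq1$,
$$
\|[\nabla\varphi,S_\varepsilon]g\|_{L^2}\lesssim\varepsilon\|S_\varepsilon|g|\|_{L^2}\lesssim\|g\|_{L^q}.
$$
The left side tends to zero for $g\in L^2\cap L^q$, and by density for all $g\in L^q$. As $f(u)\in L^q$ and $f(u)\nabla\varphi\in L^2$, it follows that $(S_\varepsilon f(u))\nabla\varphi\to f(u)\nabla\varphi$ in $L^2$. The part containing $\Delta\varphi$ converges by the duality of $L^q$ and $L^{k+2}$. Thus the second term tends to $-2\int f(u)Aw$. All bounds are locally uniform in time, so we may pass to the limit in the integrated identity.

Finally,
$$
2\int f(u)Au=\frac2{k+2}\int\nabla\varphi\cdot\nabla\big(uf(u)\big)+\int uf(u)\Delta\varphi=\frac k{k+2}\int uf(u)\Delta\varphi.
$$
The integration by parts is justified by a cutoff near $r=0$, since $uf(u)$ and $\omega\nabla(uf(u))$ are integrable and $|\nabla\varphi|\leq r$.
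\end{proof}

\section{Blow-up in dimensions $d\geq4$: Proof of Theorem \ref{main}}\label{highsec}

In this section $n\geq3$ and $4/n<k\leq2/\sigma\leq2$. We begin with two bounds for the nonlinearity.

\begin{lemma}\label{nonlinear}
We have $\|\omega f(u)\|_{L^2}\lesssim D$. Moreover, for each $0<\Lambda\leq1$ we can write $f(u)=f_1+f_2$, with $f_1$ and $f_2$ cylindrical, so that
\begin{equation}\label{split}
\|\omega f_1\|_{L^2}\lesssim\Lambda D^{1/2},\qquad\|r^{-\sigma}\omega f_2\|_{L^1}\lesssim\Lambda^{-1/k}D^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $k>1$. Then $n\in\{3,4\}$ and $\cN(u)=\int|u|^{k+2}$. We claim that
\begin{equation}\label{aux}
\int r^{3-n}|u|^{2k}\lesssim D.
\end{equation}
For $n=3$ this holds because $2\leq2k\leq k+2$. For $n=4$ we use $r^{-1}|u|^{2k}\leq r^{-2}u^2+|u|^{4k-2}$, Hardy's inequality, and $2\leq4k-2\leq k+2$. Now \eqref{wgn}, with $b=3-n$ and $q=2k$, gives $\|rf(u)\|_{L^2}\lesssim D$. We take $f_1=0$. By \eqref{aux} and the Cauchy-Schwarz inequality,
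$$
\|r^{-\sigma}\omega f(u)\|_{L^1}\leq\int r^{(3-n)/2}|u|^{k+1}\lesssim\|u\|_{L^2}D^{1/2}.
$$

Suppose next that $k\leq1$. Hardy's inequality and \eqref{wgn}, with $b=-2$ and $q=2$, give $\int\omega^{-2}u^2\lesssim D$ and $\int\omega^{n-3}u^4\lesssim D^2$. Since $k(n-1)\leq4$,
$$
\omega^2|u|^{2k+2}\leq(\omega^{-2}u^2)^{1-k}(\omega^{n-3}u^4)^k.
$$
Hence $\|\omega f(u)\|_{L^2}^2\lesssim D^{1+k}\leq D^2$. Let $f_1$ equal $f(u)$ on the set $\{\omega^2|u|^k\leq\Lambda\}$ and zero elsewhere. Then $\omega|f_1|\leq\Lambda|u|/\omega$. Outside this set $|u|^{k-1}\leq(\omega^2/\Lambda)^{(1-k)/k}$, and so
$$
r^{-\sigma}\omega|f_2|\leq\Lambda^{-1/k}\omega^{2/k-\sigma-1}u^2\leq\Lambda^{-1/k}\omega^{-1}u^2.
$$
Both bounds in \eqref{split} follow from $\|u/\omega\|_{L^2}\lesssim D^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T'<T$. We use \eqref{wv} with $h_0=P_\mu u_0$, where $\mu>0$. Note that $\|h(t)\|_{H^1}=\|P_\mu u_0\|_{H^1}\to0$ as $\mu\to0$. The parameters $R$ and $\mu$ will depend only on $u_0$. The parameter $\delta$ will depend on $u$ and $T'$, but no constant will depend on $\delta$.

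\emph{Step 1: The virial inequality.} By H\"older's inequality and \eqref{wgn}, with $b=0$ and $q=2$,
$$
\int_{r>R}|u|^{k+2}\leq\|u\|_{L^2}^{2-k}\Big(\int_{r>R}u^4\Big)^{k/2}\lesssim R^{-\sigma k}D.
$$
We also have $\|w\|_{L^2}\lesssim1$ and $\|\nabla_yw\|_{L^2}\leq\|\nabla_yu\|_{L^2}+\|h_0\|_{H^1}$. By Lemma \ref{nonlinear} and Hardy's inequality,
$$
\Big|\int f(u)A(u-w)\Big|\leq C_RD\|u-w\|_{H^1}\leq C_RD\big(\|h_0\|_{H^1}+\|P_\delta(u-h)\|_{H^1}\big).
$$
Inserting these bounds in \eqref{virid}, we obtain
$$
V'\leq2K(u)+C(R^{-2}+R^{-\sigma k})D+C_R\|h_0\|_{H^1}D+C_R\|P_\delta(u-h)\|_{H^1}D.
$$
Choose $R$ large and then $\mu$ small, so that the two middle terms add up to at most $c_0D$. By dominated convergence, we can next choose $\delta$ so that the integral of the last term over $[0,T']$ is at most $1$. Since $w(0)=P_\delta^\perp P_\mu^\perp u_0$, we have $\|v(0)\|_{L^2}\leq\mu^{-1}\|u_0\|_{L^2}$, and thus $|V(0)|\lesssim1$. Lemma \ref{coercive} now yields
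\begin{equation}\label{Vneg}
V(t)\leq C-c_0G(t),\qquad0\leq t\leq T'.
\end{equation}

\emph{Step 2: The variance.} Put $\psi=\varphi^{1/2}$ and $z=\psi v$. We have $\psi\lesssim\omega$, $|\nabla\psi|\lesssim1$, and $|\Delta\psi|\lesssim1/r$. Multiplying \eqref{veq} by $\psi$, we get
\begin{equation}\label{zeq}
z_t+\p_x\Delta z=F-P_\delta^\perp(\psi f(u)),\qquad F=2\nabla\psi\cdot\nabla w+w\Delta\psi.
\end{equation}
The product rule used here holds for functions supported away from $r=0$, and it extends to $H^1$ by density and Hardy's inequality. The same inequality and the identity $z_x=\psi w$ give
\begin{equation}\label{zbounds}
\|F\|_{L^2}+\|\nabla_yz_x\|_{L^2}\lesssim D^{1/2},\qquad\|z_x\|_{L^2}+\|z(0)\|_{L^2}\lesssim1.
\end{equation}
Since $\int vv_x\,\psi\Delta\psi=0$, we have $\langle z,F\rangle=V$. The right side of \eqref{zeq} is locally bounded in $L^2$, and $P_\delta^\perp z=z$. Therefore
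$$
\frac d{dt}\|z\|_{L^2}^2=2V-2\langle z,\psi f(u)\rangle.
$$
Fix $t\leq T'$, and write $\tau=1+t$ and $G=G(t)$. Integrating and using \eqref{Vneg}, we arrive at
\begin{equation}\label{variance}
\|z\|_{L^\infty_tL^2}^2+\int_0^tG(t')\,dt'\lesssim\tau+\int_0^t|\langle z,\psi f(u)\rangle|\,dt'.
\end{equation}

\emph{Step 3: The error term.} Let $0<\Lambda,N\leq1$ be constant on $[0,t]$. By \eqref{split}, \eqref{zbounds}, and H\"older's inequality in time,
\begin{equation}\label{time}
\begin{gathered}
\|F\|_{L^1_tL^2}\lesssim\tau^{1/2}G^{1/2},\qquad\|\psi f_1\|_{L^1_tL^2}\lesssim\Lambda\tau^{1/2}G^{1/2},\\
\|r^{-\sigma}\psi f_2\|_{L^{4/3}_tL^1}\lesssim\Lambda^{-1/k}\tau^{1/4}G^{1/2}.
\end{gathered}
\end{equation}
Let $\widetilde z$ be given by \eqref{duhamel} with $z_0=z(0)$, $F_1=F-\psi f_1$, and $F_2=-\psi f_2$. Then $z=P_\delta^\perp\widetilde z$, so that $P_Nz=P_N\widetilde z-P_{\min\{\delta,N\}}\widetilde z$. We apply Lemma \ref{strichartz} to these two terms, and \eqref{high} and \eqref{zbounds} to $P_N^\perp z$. This gives
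$$
\|r^\sigma z\|_{L^4_tL^\infty}\lesssim\Lambda^{-1/k}N^{1/4}\tau^{1/2}G^{1/2}+N^{-1/2}G^{1/4}.
$$With $N=G^{-1/3}$, the right side is at most $C\Lambda^{-1/k}\tau^{1/2}G^{5/12}$. Hence, by \eqref{time},
$$
\int_0^t|\langle z,\psi f(u)\rangle|\,dt'\lesssim\Lambda\tau^{1/2}G^{1/2}\|z\|_{L^\infty_tL^2}+\Lambda^{-2/k}\tau^{3/4}G^{11/12}.
$$
The norm $\|z\|_{L^\infty_tL^2}$ is finite, so Young's inequality lets us absorb it into the left side of \eqref{variance}. We obtain
$$
\int_0^tG(t')\,dt'\lesssim\tau\big(1+\Lambda^2G+\Lambda^{-2/k}G^{11/12}\big).
$$
Take $\theta=\frac k{12(k+1)}$ and $\Lambda=G^{-\theta/2}$. The right side is then at most $C\tau G^{1-\theta}$. By Lemma \ref{ode}, $T'$ is bounded by a constant depending only on $d$, $k$, and $u_0$. Since $T'<T$ was arbitrary, the theorem is proved.
\end{proof}

\section{Blow-up in dimension three: Proof of Theorem \ref{main3}}\label{threesec}

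Now $n=2$ and $k>2$. In this range the region $r>R$ no longer contributes a small error to \eqref{virid}, so we remove the truncation.

\begin{proof}[Proof of Theorem \ref{main3}]
Apply \eqref{wgn} with $b=0$ and $q=2k-2$, and interpolate between $L^2$ and $L^{k+2}$. This gives
$$
\int r|u|^{2k}\lesssim D\int|u|^{2k-2}\lesssim D^{1+(2k-4)/k}=D^{2s_k}.
$$
Since $s_k\leq7/12$, the Cauchy-Schwarz inequality yields
\begin{equation}\label{source}
\|r^{1/2}f(u)\|_{L^1}\lesssim D^{7/12},\qquad\|r^{1/2}f(u)\|_{L^{12/7}_tL^1}\lesssim G(t)^{7/12}.
\end{equation}
A second use of \eqref{wgn}, with $b=1$ and $q=2k$, shows that $yf(u)\in L^\infty_{\rm loc}([0,T);L^2)$. We may therefore define a radial field $z\in C([0,T);L^2)$ by \eqref{duhamel}, with
$$
z_0=yv_0,\qquad F_1=2\nabla_yu,\qquad F_2=-yf(u).
$$

Take $h=0$ in \eqref{wv}. Multiplying \eqref{veq} by $y$, we find
$$
(\p_t+\p_x\Delta)(yv)=P_\delta^\perp(F_1+F_2),\qquad yv(0)=P_\delta^\perp z_0.
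$$
By uniqueness for the linear equation in tempered distributions, $yv=P_\delta^\perp z$. Thus $V=\langle\chi(r/R)P_\delta^\perp z,\nabla_yP_\delta^\perp u\rangle$. Integrate \eqref{virid} in time, and let $R\to\infty$ and then $\delta\to0$. All terms converge by dominated convergence, because $yf(u)$ is locally bounded in $L^2$. Using Lemma \ref{coercive}, we get
\begin{equation}\label{Vneg3}
\langle z(t),\nabla_yu(t)\rangle=\langle z_0,\nabla_yu_0\rangle+2\int_0^tK(u)\,dt'\leq C-2c_0G(t).
\end{equation}

Fix $t<T$ and $L>0$, and write again $\tau=1+t$ and $G=G(t)$. The operator $\Pi_L$ is nonnegative and commutes with $U(t)$. Hence
$$
0\leq\langle\Pi_Lz(t),z(t)\rangle=\langle\Pi_Lz_0,z_0\rangle+\int_0^t\big(4\langle\Pi_Lz,\nabla_yu\rangle-2\langle\Pi_Lz,yf(u)\rangle\big)\,dt'.
$$
Conservation of mass gives $\|(1-\Pi_L)\nabla_yu\|_{L^2}\lesssim L$. Together with \eqref{source} and \eqref{Vneg3}, this leads to
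$$
\int_0^tG(t')\,dt'\lesssim\tau+\tau L\|z\|_{L^\infty_tL^2}+G^{7/12}\|r^{1/2}\Pi_Lz\|_{L^{12/5}_tL^\infty}.
$$
We have $\|F_1\|_{L^1_tL^2}\lesssim\tau^{1/2}G^{1/2}$ and $\tau\leq G$. So Lemma \ref{strichartz3} and \eqref{source} give
\begin{align*}
\|z\|_{L^\infty_tL^2}&\lesssim\tau^{1/2}G^{1/2}+\tau^{1/12}G^{7/12}\lesssim\tau^{5/12}G^{7/12},\\
\|r^{1/2}\Pi_Lz\|_{L^{12/5}_tL^\infty}&\lesssim L^{-1/4}\tau^{1/2}G^{1/2}+L^{-1/2}G^{7/12}.
\end{align*}
Choosing $L=\tau^{-1/2}G^{2/5}$, we conclude that
$$
\int_0^tG(t')\,dt'\lesssim\tau+(\tau^{11/12}+\tau^{5/8})G^{59/60}+\tau^{1/4}G^{29/30}\lesssim\tau G^{59/60}.
$$
Lemma \ref{ode} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first statement in (i) follows from Proposition \ref{local} and the two theorems. For the second, take $u_0=\lambda Q$ with $\lambda>1$. Then $X(u_0)=\lambda^{2/s_k}>1$ and $Y(u_0)=X(u_0)^{dk/4}$. The function $X\mapsto dX-\frac4kX^{dk/4}$ has its strict maximum $2s_k$ at $X=1$, so \eqref{XY} shows that \eqref{ME} and \eqref{above} hold. Letting $\lambda\downarrow1$ settles the case $d\geq4$. For $d=3$ we note in addition that both conditions are open in $H^1$, and that the $x$-derivatives of cylindrical Schwartz functions are dense in $H^1_c$.

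In (ii) the nonlinearity is a polynomial. The classical energy method (see \cite{Sa0}) gives a unique maximal solution in $C([0,T);H^m)$. It conserves $M$ and $E$, and its $H^m$-norm tends to infinity as $t\uparrow T$ if $T<\infty$. By uniqueness it is cylindrical, so Theorem \ref{main} gives $T\leq T_*$.
\end{proof}

\end{document}
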